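\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conj}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HN}{\mathsf H_N}
\newcommand{\I}{\mathcal I}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ten}{\otimes}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}

\begin{document}

\title[Weak free complementation]{Weak free complementation of amenable subalgebras in free gaussian von Neumann algebras}
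\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Popa's weak free complementation conjecture: every amenable von Neumann subalgebra of a free group factor is freely independent from a copy of $L(\F_\infty)$ inside that factor. More generally, this holds for every subalgebra of finite $1$-bounded entropy in $P*L(\F_\infty)$, where $P$ is Connes embeddable. We construct a free Brownian motion which remains a semimartingale when the subalgebra is added to its filtration, and we subtract its drift.
\end{abstract}

\maketitle

\section{Background and statement of results}

\subsection{Amenable subalgebras of free group factors}
A long line of work shows that an amenable subalgebra can occupy only a small part of a free group factor. Popa proved that the algebra of one generator is maximal amenable \cite{Po83}, and Voiculescu proved that $L(\F_n)$ has no Cartan subalgebra \cite{Vo96}. Ozawa and Popa then controlled the normalizer of every amenable subalgebra.

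\begin{theorem}[\cite{OP10}]
If $Q\subset L(\F_n)$ is diffuse and amenable, then the normalizer of $Q$ generates an amenable von Neumann algebra.
\end{theorem}

This property, strong solidity, was given a relative form for crossed products by Popa and Vaes \cite{PV14}, and for generalized $q$-gaussian algebras with coefficients by Junge and Udrea \cite{JU15}. For the free group factors themselves, a stronger statement was conjectured by Peterson and Thom. Hayes \cite{Ha22} reduced it to a strong convergence problem for random matrices, which was solved in \cite{BeCa22,BoCo23}.

\begin{theorem}[\cite{Ha22,BeCa22,BoCo23}]
Every diffuse amenable subalgebra of $L(\F_n)$ is contained in a unique maximal amenable subalgebra.
\end{theorem}

Both theorems say that a maximal amenable subalgebra behaves like one side of a free product. Call $Q\subset M$ \emph{freely complemented} if $M=Q*N$ for some subalgebra $N$. Popa asked whether all maximal amenable subalgebras of $L(\F_n)$ are freely complemented, and he conjectured that at least the following is true (see \cite{Po21,BDH24}).

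\begin{conj}[Weak free complementation]\label{conj}
For every amenable von Neumann subalgebra $Q\subset L(\F_n)$, $2\le n\le\infty$, there is a Haar unitary in $L(\F_n)$ which is freely independent from $Q$.
\end{conj}

Such a unitary exists in the ultrapower, by Popa's theorem \cite{Po95}. The difficulty is to find one in the factor itself, where infinitely many moment conditions have to hold exactly. The closest earlier result we know is that of Boschert, Davis and Hiatt \cite{BDH24}, who verified the conjecture for the explicit maximal amenable abelian subalgebras known at the time, including the radial one. More recently, flows of automorphisms were used to prove that all free group factors are isomorphic \cite{OAI26}. Shlyakhtenko \cite{Sh26} has developed that method further, for semicircular C$^*$-algebras and in the direction of free absorption and complementation. Our argument does not use these flows.

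\subsection{Non-commutative probability}
We recall the three constructions on which the proof rests.

\subsubsection{The free gaussian functor}
For a real Hilbert space $H$, the algebra $\Gamma_0(H)$ is generated by semicircular elements $s(h)$, linear in $h\in H$, with $\tau(s(h)^2)=\|h\|^2$. Orthogonal vectors give free elements, so $\Gamma_0(H)\cong L(\F_{\dim H})$ \cite{VDN92}. An isometric embedding of $L^2([0,1])$ into $H$ gives a free Brownian motion $B_t=s(1_{[0,t]})$.

\subsubsection{Random matrices}
We use Voiculescu's asymptotic freeness theorem in the following form (see \cite{Vo91} and \cite[Chapter 5]{AGZ10}).

\begin{theorem}\label{voi}
Let $(P^{(N)}_j)_{j\ge1}$ be deterministic Hermitian contractions of size $N$ which converge in distribution to $(p_j)_{j\ge1}$, and let $(X_i)_{i\ge 1}$ be independent GUE matrices. Then $(P^{(N)},X)$ converges in distribution, in probability, to $(p,s)$, where $s$ is a standard free semicircular family which is free from $p$. Moreover $\mathbb P(\|X_i\|\le3)\to1$ for each $i$.
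\end{theorem}

\subsubsection{Innovations}
In classical probability, a process whose law has finite entropy relative to Wiener measure is the sum of a Brownian motion and a square integrable adapted drift \cite{Fo85}. That Brownian motion, called the innovation in filtering theory \cite{FKK72}, is \emph{exactly} independent of the information available at time zero. Biane, Capitaine and Guionnet \cite{BCG03} brought such drifts, together with a free version of L\'evy's characterization of Brownian motion, into the study of free entropy. A conditional form of their entropy inequality is proved in \cite{JP24}.

\subsection{Weak free complementation}
Throughout, tracial von Neumann algebras have separable predual and subalgebras are unital. We write $h(Q:M)$ for Hayes' $1$-bounded entropy of $Q$ in the presence of $M$ (see Section \ref{micro}). It is at most zero when $Q$ is amenable.

\begin{main}\label{A}
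Let $P$ be a Connes embeddable tracial von Neumann algebra, let $H$ be a separable infinite dimensional real Hilbert space, and put $M=P*\Gamma_0(H)$. Let $Q\subset M$ be a von Neumann subalgebra which is amenable, or more generally satisfies $h(Q:M)<\infty$. For every $\eps>0$ there are an orthonormal sequence $(w_j)_{j\ge1}$ in $H$ and standard semicircular elements $z_j\in M$ such that
\begin{enumerate}
\item $Q,z_1,z_2,\ldots$ are freely independent;
\item $\sum_j\|z_j-s(w_j)\|_2^2\le\eps$.
\end{enumerate}
\end{main}

No assumption is made on the position of $Q$ relative to the free product decomposition. Taking $P=\C$ settles Conjecture \ref{conj}.

\begin{mcor}\label{B}
Let $2\le n\le\infty$ and let $Q\subset L(\F_n)$ be an amenable von Neumann subalgebra. Then there is a subfactor $N\subset L(\F_n)$, isomorphic to $L(\F_\infty)$, which is freely independent from $Q$. In particular, Conjecture \ref{conj} holds, and $Q$ is freely complemented in an intermediate subfactor $Q\vee N\cong L(\F_\infty)$.
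\end{mcor}

For example, every self-adjoint element of $L(\F_n)$ is free from some semicircular element of $L(\F_n)$. The case $n=\infty$ follows directly from Theorem \ref{A}. For finite $n$, and in the next corollary, we also use the isomorphism $L(\F_n)\cong L(\F_\infty)$ of \cite{OAI26}.

\begin{mcor}\label{C}
Let $M$ be one of the following factors:
\begin{enumerate}
\item a free product of two Connes embeddable $\mathrm{II}_1$ factors;
\item a $q$-gaussian factor $\Gamma_q(\R^n)$, where $2\le n<\infty$ and $|q|$ is smaller than the constant $q_0(n)$ of \cite{GS14}.
\end{enumerate}
Then every subalgebra $Q\subset M$ with $h(Q:M)<\infty$, and in particular every amenable subalgebra, is freely independent from a copy of $L(\F_\infty)$ in $M$.
\end{mcor}

We do not prove that $N$ can be chosen so that $Q\vee N=M$ when $Q$ is maximal amenable. The stronger question of Popa is therefore not settled here. Nor do we treat all values of $q$, or freeness with amalgamation over an algebra of coefficients.

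\subsection{Comments on the proofs and structure of the article}
Suppose that a free Brownian motion $B$ in $M$ is a semimartingale for the enlarged filtration $M_t=W^*(Q,B_r:r\le t)$. Then $B$ minus its drift is a free Brownian motion which lies in $M$ and is free from $Q$. So the problem is to find such a $B$. An arbitrary choice has no reason to work, because $Q$ together with the exact past of $B$ might determine its future.

To choose $B$, we measure the information that $Q$ carries about the generators in a random matrix model. An amenable algebra has essentially one microstate up to unitary conjugacy, so this information amounts to the choice of one unitary matrix. After a little gaussian noise has been added, the information about $m$ generators is therefore $O(\log m)$. By the chain rule, most generators are then almost independent of all the data considered so far, and can take the place of the added noise. We repeat this substitution with smaller and smaller noise. In the limit no added noise is left, and we obtain an infinite dimensional subspace $V\subset H$ about which $Q$ carries only a bounded amount of information. Any Brownian motion built on $V$ will do.

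The use of gaussian estimates against the small size of the microstate space of an amenable algebra goes back to \cite{Vo96,HJNS21,Ha22}. The passage from entropy to drift follows \cite{Fo85,BCG03,JP24}. The new step is the construction of $V$. Strong convergence is not needed.

Section 2 collects the preliminaries. Section 3 sets up the matrix model, and Section 4 constructs $V$. Section 5 proves the free L\'evy theorem in the form we need, where the drift is only square integrable. The main results are deduced in Section 6.

\section{Preliminaries}

\subsection{An averaging estimate}
Let $K$ be a real Hilbert space. We use the usual Fock space description (see \cite{Sh99})
\[
L^2(P*\Gamma_0(K))=\bigoplus_{m\ge0}L^2(P)\ten\bigl(K_\C\ten L^2(P)\bigr)^{\ten m}.
\]
Put $\ell(h)\xi=1\ten h\ten\xi$ and $r(h)\xi=\xi\ten h\ten1$. Left and right multiplication by $s(h)$ are $\ell(h)+\ell(h)^*$ and $r(h)+r(h)^*$. In particular $\|s(h)\|=2\|h\|$.

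\begin{lemma}\label{average}
If $h_1,\ldots,h_n\in K$ are orthonormal and $x,y\in P*\Gamma_0(K)$, then
\[
\Bigl|\sum_{j=1}^n\tau\bigl(x\,s(h_j)\,y\,s(h_j)\bigr)-n\,\tau(x)\tau(y)\Bigr|\le4\sqrt n\,\|x\|_2\|y\|_2 .
\]
\end{lemma}

\begin{proof}
Write $\ell_j=\ell(h_j)$ and $r_j=r(h_j)$, and let $e$ be the projection onto $\C1$. The $\ell_j$ are isometries with orthogonal ranges, and so are the $r_j$. Moreover $\ell_j^*r_j=r_j\ell_j^*+e$. Hence
\[
\sum_j(\ell_j+\ell_j^*)(r_j+r_j^*)-ne=\sum_j\ell_jr_j+\sum_j\ell_jr_j^*+\sum_jr_j\ell_j^*+\Bigl(\sum_jr_j\ell_j\Bigr)^*.
\]
Each of the four sums has the form $\sum_jV_jT_j$, with isometries $V_j$ having orthogonal ranges and contractions $T_j$. Its norm is therefore at most $\sqrt n$.
\end{proof}

\subsection{Microstates and $1$-bounded entropy}\label{micro}
Let $\HN$ be the space of Hermitian $N\times N$ matrices, with normalized trace $\tr$ and $\|Z\|_2=\tr(Z^2)^{1/2}$. Let $q=(q_j)$ and $y=(y_j)$ be sequences of self-adjoint elements of norm at most $2$ generating $Q$ and $M$, respectively. Denote by $\Gamma_N(n)$ the set of tuples $(A_1,\ldots,A_n,Y_1,\ldots,Y_n)$ in $\HN$, with operator norms at most $3$, such that
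\[
|\tr w(A,Y)-\tau(w(q,y))|<1/n
\]
for every monomial $w$ of degree at most $n$ in these variables.

For $k\le n$ and $\delta>0$, let $K_N(k,\delta,n)$ be the smallest size of a set of $k$-tuples $A^\alpha$ in $\HN$, with operator norms at most $3$, having the following property. For every $(A,Y)\in\Gamma_N(n)$ there are an index $\alpha$ and a unitary $U$ with $\|U^*A_jU-A_j^\alpha\|_2<\delta$ for all $j\le k$. Then
\[
h(Q:M)=\sup_{k,\delta}\ \inf_{n}\ \limsup_{N\to\infty}\ N^{-2}\log K_N(k,\delta,n).
\]
This number, which comes from Jung's work \cite{Ju07a}, does not depend on the generators \cite{Ha18,HJNS21}.

If $Q$ is amenable, it is hyperfinite \cite{Co76}, so any two trace preserving embeddings of $Q$ into a matrix ultraproduct are unitarily conjugate (see \cite{Ju07b}). Thus, for given $k$ and $\delta$, there is an $n$ such that $K_N(k,\delta,n)\le1$ for all large $N$. In particular $h(Q:M)\le0$.

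\subsection{Relative entropy}
Give $\HN^m$ the inner product
\[
\langle Z,Z'\rangle=N^2\sum_j\tr(Z_jZ_j'),
\]
and write $|Z|$ for the corresponding norm. The standard gaussian measure $\gamma$ of this Euclidean space is the law of $m$ independent GUE matrices. The letter $G$ always denotes a standard gaussian vector which is independent of all other variables.

For random vectors $Z,Z'$, let $D(Z\|Z')$ be the relative entropy of their laws, and put $D(Z)=D(Z\|G)$. Put also $D(Z\mid T)=D((T,Z)\|(T,G))$. This is the mean relative entropy of the conditional law of $Z$ given $T$ with respect to $\gamma$. We use four standard facts (see \cite{BLM13}).
\begin{enumerate}
\item[(E1)] Relative entropy does not increase when the same Markov kernel is applied to both arguments. Moreover $D(T,Z)=D(T)+D(Z\mid T)$ and $D(Z\mid T)\le D(Z\mid T,T')$.
\item[(E2)] $D(Z+\la G\,\|\,Z'+\la G)\le\E|Z-Z'|^2/(2\la^2)$.
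\item[(E3)] If $\E\,e^{F(G)}=1$ and $F(Z)$ is integrable, then $\E F(Z)\le D(Z)$.
\item[(E4)] If $F$ is $L$-Lipschitz, then $|\E F(Z)-\E F(G)|\le L\sqrt{2D(Z)}$.
\end{enumerate}

\section{A matrix model in which the subalgebra is deterministic}

From now on $P$, $H$, $M$ and $Q$ are as in Theorem \ref{A}. Fix an orthonormal basis $(e_i)$ of $H$, and put $s_i=s(e_i)$. Fix self-adjoint contractions $(p_j)$ generating $P$ and $(q_j)$ generating $Q$, and a constant $c>\max\{h(Q:M),0\}$.

\begin{prop}\label{model}
There are integers $k_N\to\infty$ and, for all large $N$, matrices $A_1,\ldots,A_{k_N}\in\HN$ of norm at most $3$, a Borel set $\Omega_N\subset\HN^{k_N}$ and a Borel map $U:\Omega_N\to\mathcal U(N)$ such that:
\begin{enumerate}
\item $\gamma(\Omega_N)\ge e^{-cN^2}$;
\item $\|X_i\|\le3$ for all $X\in\Omega_N$ and $i\le k_N$;
\item for every non-commutative polynomial $f$,
\[
\lim_{N\to\infty}\ \sup_{X\in\Omega_N}\bigl|\tr f\bigl(A,U(X)^*XU(X)\bigr)-\tau(f(q,s))\bigr|=0 .
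\]
\end{enumerate}
\end{prop}

\begin{proof}
Use the generators $y=(p_1,s_1,p_2,s_2,\ldots)$ of $M$. Fix $k$, choose $\delta<3^{-k}k^{-2}$, and choose $n\ge2k$ such that $K_N(k,\delta,n)\le\frac12e^{cN^2}$ for all large $N$.

Since $P$ is Connes embeddable, there are deterministic Hermitian contractions $P^{(N)}_j$ converging in distribution to $(p_j)$. By Kaplansky's density theorem, we can choose self-adjoint polynomials $f_j$, $j\le n$, such that the $f_j(p,s)$ are contractions as close as we wish to $q_j$ in $\|\cdot\|_2$. Let $X$ be a sequence of independent GUE matrices. Let $A'_j$ be obtained from $f_j(P^{(N)},X)$ by truncating its spectrum to $[-2,2]$. By Theorem \ref{voi}, the truncation error tends to zero in probability in every normalized Schatten norm of finite order. So, if the $f_j$ are chosen well enough, the matrices $A'$ together with the first $n$ terms of $(P_1^{(N)},X_1,P_2^{(N)},X_2,\ldots)$ belong to $\Gamma_N(n)$ with probability tending to one.

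For a $k$-tuple $A$, let $\Omega(A)$ be the set of $X\in\HN^k$ with $\|X_i\|\le3$ for which some unitary $U$ satisfies
\begin{equation}\label{close}
|\tr w(A,U^*XU)-\tau(w(q,s))|<2/k
\end{equation}
for all monomials $w$ of degree at most $k$. Let $(A^\alpha)$ be a set as in the definition of $K_N(k,\delta,n)$. Replacing $U^*A'U$ by $A^\alpha$ changes the trace of such a monomial by at most $k3^{k-1}\delta<1/k$. Hence the sets $\Omega(A^\alpha)$ cover a set of measure at least $1/2$ for large $N$. One of them has measure at least $e^{-cN^2}$.

Condition \eqref{close} is open in $(X,U)$. So $\Omega(A)$ is Borel, and we can take $U(X)$ to be the first suitable element of a fixed dense sequence in $\mathcal U(N)$. Finally, let $k=k_N$ tend to infinity slowly enough.
\end{proof}

In what follows, $X$ has the law $\gamma$ conditioned on $\Omega_N$, and $U=U(X)$. Let $H_0$ be the linear span of the $e_i$. For $v=\sum_iv_ie_i\in H_0$ and large $N$, put
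\[
X(v)=\sum_iv_iX_i,\qquad Y(v)=U^*X(v)U .
\]
For a tuple $\bv=(v_1,\ldots,v_m)$ we write $Y(\bv)=(Y(v_1),\ldots,Y(v_m))$, and likewise for $X$ and $s$. If $\bv$ is orthonormal, Proposition \ref{model}(3) gives
\begin{equation}\label{norm}
|X(\bv)|^2=|Y(\bv)|^2=mN^2+o(N^2),\qquad\text{uniformly on }\Omega_N .
\end{equation}

\section{Finite entropy produces a subspace of bounded information}

Fix a free ultrafilter $\omega$ on $\mathbb N$.

\begin{defi}
Let $V\subset H_0$ be a finite dimensional subspace with orthonormal basis $\bv$, and let $0<\la<1$. Put
\[
Y_\la(\bv)=\sqrt{1-\la^2}\,Y(\bv)+\la G,\qquad \I_\la(V)=\lim_{N\to\omega}N^{-2}D(Y_\la(\bv)).
\]
\end{defi}

The number $\I_\la(V)$ does not depend on the basis, because $\gamma$ is rotation invariant. By (E1), it increases with $V$ and decreases with $\la$. The first lemma says that it grows very slowly with the dimension.

\begin{lemma}\label{log}
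If $\dim V=m\ge1$, then $\I_\la(V)\le c+\log(1+2\pi\sqrt m)+2\la^{-2}$.
\end{lemma}

\begin{proof}
Put $\delta=m^{-1/2}$. The operator norm ball of radius $\pi$ in $\HN$ has a $\delta$-net with at most $(1+2\pi/\delta)^{N^2}$ elements. Its image under $Z\mapsto e^{iZ}$ is a $\delta$-net $\mathcal W$ of $\mathcal U(N)$. Choose $W\in\mathcal W$ as a Borel function of $X$ with $\|W-U\|\le\delta$, and put $Y'=W^*X(\bv)W$.

Before conditioning on $\Omega_N$, the tuple $X(\bv)$ has law $\gamma$, which is invariant under conjugation by a fixed unitary. Summing over the possible values of $W$, we see that the law of $Y'$ is dominated by $e^{cN^2}|\mathcal W|\,\gamma$. The same then holds for $Y'_\la=\sqrt{1-\la^2}\,Y'+\la G$. Therefore
\[
D(Y_\la(\bv))\le D(Y_\la(\bv)\,\|\,Y'_\la)+cN^2+\log|\mathcal W| .
\]
Since $|Y(\bv)-Y'|\le2\delta|X(\bv)|$, (E2) and \eqref{norm} bound the first term on the right by $2\la^{-2}N^2+o(N^2)$.
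\end{proof}

The next lemma replaces the added noise by generators of $M$, and at the same time adds one new direction. The resulting subspace needs only an arbitrarily small amount of new noise. The comparison of entropies in its proof is a form of the Wasserstein continuity estimate of Polyanskiy and Wu \cite{PW16}.

\begin{lemma}\label{substitute}
Let $V\subset H_0$ have an orthonormal basis $\bv=(v_1,\ldots,v_m)$, $m\ge0$. Let $\la,\la'\in(0,1)$ and $\delta>0$. There are orthonormal vectors $f_1,\ldots,f_{m+1}\in H_0$, orthogonal to $V$, such that the span $V'$ of the orthonormal vectors
\[
v_i'=\sqrt{1-\la^2}\,v_i+\la f_i\quad(i\le m),\qquad v'_{m+1}=f_{m+1}
\]
satisfies $\I_{\la'}(V')\le\I_\la(V)+\delta$.
\end{lemma}

\begin{proof}
{\bf Step 1: choice of the vectors.}
Let $K$ be a large integer. Choose $(m+1)$-tuples $\mathbf f^{(1)},\ldots,\mathbf f^{(K)}$ in $H_0$ which, together with $\bv$, form an orthonormal family. Put $T=Y_{\la'}(\bv)$ and $E_k=Y_{\la'}(\mathbf f^{(k)})$, with independent gaussian parts. By (E1),
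\[
\sum_{k=1}^KD(E_k\mid T)\le\sum_{k=1}^KD(E_k\mid T,E_1,\ldots,E_{k-1})\le D(T,E_1,\ldots,E_K).
\]
By Lemma \ref{log}, there is a $k$ such that
\begin{equation}\label{eta}
\lim_{N\to\omega}\frac{D(E_k\mid T)}{N^2}\le\eta_K:=\frac{c+\log\bigl(1+2\pi\sqrt{m+K(m+1)}\bigr)+2(\la')^{-2}}{K}.
\end{equation}
Note that $\eta_K\to0$ as $K\to\infty$. We take $(f_1,\ldots,f_{m+1})=\mathbf f^{(k)}$, and we write $E_k=(E,E')$ with $E\in\HN^m$ and $E'\in\HN$.

{\bf Step 2: comparison with independent noise.}
Put $a=\sqrt{1-\la^2}$ and
\[
Z=(aT+\la E,\,E'),\qquad Z^0=(aT+\la G,\,G'),
\]
where $(G,G')$ is an independent standard gaussian vector. Then $Z$ has the law of $Y_{\la'}(\bv')$. Define $\beta=a\sqrt{1-(\la')^2}$ and $\mu=\sqrt{1-\beta^2}$, so that $\mu\ge\la$. The vector $aT+\la G$ has the law of $Y_\mu(\bv)$. Hence, by (E1),
\begin{equation}\label{two}
D(Z^0)=D(Y_\mu(\bv))\le D(Y_\la(\bv)),\qquad D(Z\|Z^0)\le D(E_k\mid T).
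\end{equation}
Let $\varphi$ be the logarithm of the density of $Y_\mu(\bv)$ with respect to $\gamma$. Then
\begin{equation}\label{identity}
D(Z)=D(Z\|Z^0)+D(Z^0)+\E\varphi(aT+\la E)-\E\varphi(aT+\la G).
\end{equation}
Explicitly, $\varphi(z)=\varphi_1(z)-\frac{\beta^2}{2\mu^2}|z|^2-mN^2\log\mu$, where
\[
\varphi_1(z)=\log\E\exp\Bigl(\frac{\beta\langle z,Y(\bv)\rangle}{\mu^2}-\frac{\beta^2|Y(\bv)|^2}{2\mu^2}\Bigr).
\]
By \eqref{norm}, both $\E|aT+\la E|^2$ and $\E|aT+\la G|^2$ equal $mN^2+o(N^2)$. So the quadratic part of $\varphi$ contributes $o(N^2)$ to \eqref{identity}. Again by \eqref{norm}, the function $\varphi_1$ is Lipschitz with constant at most $2N\sqrt m/\la^2$ for large $N$. Apply (E4) conditionally on $T$, and then use Jensen's inequality and (E1). This gives
\[
\bigl|\E\varphi_1(aT+\la E)-\E\varphi_1(aT+\la G)\bigr|\le\frac{2N\sqrt m}{\la}\sqrt{2D(E_k\mid T)} .
\]
Combining this with \eqref{eta}, \eqref{two} and \eqref{identity}, we obtain
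\[
\I_{\la'}(V')\le\I_\la(V)+\eta_K+2\la^{-1}\sqrt{2m\eta_K}.
\]
It remains to take $K$ large.
\end{proof}

We now iterate the lemma and return to the algebra $M$. Neither matrices nor added noise appear in the resulting statement.

\begin{prop}\label{bessel}
For every $\eps>0$ there is an infinite dimensional closed subspace $V\subset H$ such that, for every finite orthonormal family $w_1,\ldots,w_r$ in $V$,
\begin{equation}\label{bes}
\sum_{j=1}^r\bigl\|E_{W^*(Q,\,s(w_1),\ldots,s(w_{j-1}))}\bigl(s(w_j)\bigr)\bigr\|_2^2\le\eps .
\end{equation}
\end{prop}

\begin{proof}
Put $\la_k=2^{-k-1}$ and $V_0=\{0\}$. Obtain $V_{k+1}$ from $V_k$ by Lemma \ref{substitute}, with $\la=\la_k$, $\la'=\la_{k+1}$ and $\delta=2^{-k-2}\eps$. This gives orthonormal bases $(v_1^{(k)},\ldots,v_k^{(k)})$ of $V_k$ with
\[
\I_{\la_k}(V_k)\le\eps/2,\qquad\|v_i^{(k+1)}-v_i^{(k)}\|\le2\la_k .
\]
The limits $v_i=\lim_kv_i^{(k)}$ form an orthonormal sequence. Let $V$ be its closed span.

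For $j\le r$, let $f_j$ be a self-adjoint polynomial in finitely many of the $q_i$ and in $j-1$ further variables. We claim that
\begin{equation}\label{test}
\sum_{j=1}^r\Bigl(\tau\bigl(f_j\,s(w_j)\bigr)-\tfrac12\tau(f_j^2)\Bigr)\le\eps/2,
\end{equation}
where $f_j$ is evaluated at $(q,s(w_1),\ldots,s(w_{j-1}))$. Taking the supremum over the $f_j$ in \eqref{test} gives \eqref{bes}.

The left side of \eqref{test} is continuous in $\bw=(w_1,\ldots,w_r)$. So we may assume that the $w_j$ lie in the span of $v_1,\ldots,v_m$ for some $m$. For $k\ge m$, let $\bw^{(k)}$ be the orthonormal family in $V_k$ which has the same coefficients with respect to $v_1^{(k)},\ldots,v_m^{(k)}$. Then $\bw^{(k)}\to\bw$.

For $z\in\HN^r$, put $F_j(z)=f_j(A,z_1,\ldots,z_{j-1})\in\HN$ and
\[
F(z)=\sum_{j=1}^r\Bigl(\langle F_j(z),z_j\rangle-\tfrac12|F_j(z)|^2\Bigr).
\]
The matrices $A$ are deterministic. Integrating successively in $z_r,\ldots,z_1$ therefore shows that $\E\,e^{F(G)}=1$. By (E3),
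\[
\lim_{N\to\omega}N^{-2}\,\E F\bigl(Y_{\la_k}(\bw^{(k)})\bigr)\le\I_{\la_k}(V_k)\le\eps/2 .
\]
Now $N^{-2}F$ is the normalized trace of a fixed polynomial in $A$ and $z$. Substitute $z=\sqrt{1-\la_k^2}\,Y(\bw^{(k)})+\la_kG$ and expand. By Proposition \ref{model}(3), the terms without $G$ converge to the left side of \eqref{test}, evaluated at $\sqrt{1-\la_k^2}\,s(\bw^{(k)})$ in place of $s(\bw)$. The other terms contribute $O(\la_k)$ in the limit, with a constant independent of $k$. This follows from H\"older's inequality, since $\|A_i\|\le3$ and the expected moments of $Y(w_j^{(k)})$ and of $G_j$ converge to those of a standard semicircular element. Letting $k\to\infty$ proves \eqref{test}.
\end{proof}

\section{The innovation is a free Brownian motion}

Fix $\eps>0$ and a subspace $V$ as in Proposition \ref{bessel}. Identify $V$ with the real Hilbert space $L^2([0,1])$, and put
\[
B_t=s(1_{[0,t]}),\qquad M_t=W^*(Q,B_r:r\le t)\qquad(0\le t\le1).
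\]

\subsection{The drift}

\begin{lemma}\label{drift}
There is $b\in L^2([0,1];L^2(M)_{\rm sa})$ with $\int_0^1\|b(t)\|_2^2\,dt\le\eps$ such that the processes
\[
C_t=\int_0^tb(r)\,dr,\qquad I_t=B_t-C_t
\]
satisfy $I_t\in L^2(M_t)$ and $E_{M_r}(I_t-I_r)=0$ for all dyadic $r<t$ in $[0,1]$.
\end{lemma}

\begin{proof}
Fix $n$, put $t_j=j2^{-n}$, and define
\[
b_n(t)=2^nE_{M_{t_j}}(B_{t_{j+1}}-B_{t_j})\qquad\text{for }t_j\le t<t_{j+1}.
\]
Let $n'\ge n$. Choose an orthonormal basis of the dyadic step functions of order $n'$ as follows. List first a basis of the functions supported in $[t_0,t_1]$, then one for $[t_1,t_2]$, and so on. Begin each block with the normalized indicator function of its interval. Apply \eqref{bes} to this basis, keeping only the first term of each block. As $n'\to\infty$, the algebra in the term of the $j$-th block increases to $M_{t_j}$. Hence
\[
\int_0^1\|b_n(t)\|_2^2\,dt=\sum_j2^n\bigl\|E_{M_{t_j}}(B_{t_{j+1}}-B_{t_j})\bigr\|_2^2\le\eps .
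\]
Let $b$ be a weak limit point of $(b_n)$. For dyadic $r<t$ and all large $n$, we have
\[
\int_0^tb_n\in L^2(M_t),\qquad E_{M_r}\Bigl(\int_r^tb_n\Bigr)=E_{M_r}(B_t-B_r).
\]
Both properties pass to the weak limit.
\end{proof}

\subsection{Taylor estimates}
We do not yet know that $I_t$ is bounded, so we use exponentials as test functions. Let $\widetilde M$ be a tracial von Neumann algebra. Fix $a_1,\ldots,a_k\in\widetilde M$ and $\alpha_1,\ldots,\alpha_k\in\R$. For $x\in L^2(\widetilde M)_{\rm sa}$, viewed as an affiliated self-adjoint operator, put
\begin{equation}\label{Phi}
\Phi(x)=\tau\bigl(a_1e^{i\alpha_1x}a_2e^{i\alpha_2x}\cdots a_ke^{i\alpha_kx}\bigr).
\end{equation}

\begin{lemma}\label{taylor}
There are a constant $L$, a finite complex measure $\nu$ on a compact space, and maps $\mathcal D,g_\theta,g'_\theta:L^2(\widetilde M)_{\rm sa}\to\widetilde M$, with $\theta$ in that space, having the following properties.
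\begin{enumerate}
\item Each of these maps is bounded by $L$ in operator norm and is $L$-Lipschitz for $\|\cdot\|_2$. Its value at $x$ lies in the von Neumann algebra generated by the $a_i$ and the spectral projections of $x$.
\item For $x,y\in L^2(\widetilde M)_{\rm sa}$,
\[
|\Phi(x+y)-\Phi(x)-\tau(\mathcal D(x)y)|\le L\|y\|_2^2 .
\]
\item Put $\mathcal S(x;y)=\int\tau\bigl(g_\theta(x)\,y\,g'_\theta(x)\,y\bigr)\,d\nu(\theta)$. If $y$ is bounded, then
\[
|\Phi(x+y)-\Phi(x)-\tau(\mathcal D(x)y)-\mathcal S(x;y)|\le L\|y\|^3 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $x$ and $y$ are bounded, and use Duhamel's formula
\[
\frac d{du}e^{i\alpha(x+uy)}=i\alpha\int_0^1e^{i\sigma\alpha(x+uy)}\,y\,e^{i(1-\sigma)\alpha(x+uy)}\,d\sigma .
\]
It expresses the $p$-th derivative of $u\mapsto\Phi(x+uy)$ as an integral of traces of products, against a fixed finite measure. Each product contains $p$ copies of $y$, the elements $a_i$, and a bounded number of unitaries $e^{i\beta(x+uy)}$ with $|\beta|\le\max_i|\alpha_i|$. By traciality, the first derivative at zero has the form $\tau(\mathcal D(x)y)$, and the second has the form $2\mathcal S(x;y)$. The second and third derivatives are bounded by constant multiples of $\|y\|_2^2$ and $\|y\|^3$, with constants independent of $x$. Thus (2) and (3) follow from Taylor's formula.

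Duhamel's formula also gives $\|e^{i\beta x}-e^{i\beta x'}\|_2\le|\beta|\,\|x-x'\|_2$, which proves (1). All statements now extend to square integrable elements by spectral truncation.
\end{proof}

\subsection{The free L\'evy theorem}
The next result is a variant of the free L\'evy characterization in \cite{BCG03}. We prove it by Lindeberg's replacement method. The increments of $B$ need not be free from the past $M_t$. Their quadratic variation is nevertheless the free one, by Lemma \ref{average}.

\begin{theorem}\label{levy}
For dyadic $r<t$ in $[0,1]$, the element $I_t-I_r$ is bounded, is semicircular of variance $t-r$, and is freely independent from $M_r$.
\end{theorem}

\begin{proof}
Let $\widetilde M=P*\Gamma_0(H\oplus L^2([0,1]))$. Let $B'$ be the free Brownian motion associated with the second summand, so that $B'$ is free from $M$. It suffices to prove that
\begin{equation}\label{goal}
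\Phi(I_t-I_r)=\Phi(B'_t-B'_r)
\end{equation}
for every function \eqref{Phi} with $a_1,\ldots,a_k\in M_r$. Indeed, taking $k=1$ and $a_1=1$ shows that $I_t-I_r$ has the semicircular distribution of variance $t-r$, and so is bounded. The products in \eqref{Phi} span a weakly dense $*$-subalgebra of $W^*(M_r,x)$. Thus \eqref{goal} also shows that $I_t-I_r$ and $B'_t-B'_r$ have the same joint distribution with $M_r$.

Let $n$ be a power of $2$. Put $\delta=(t-r)/n^2$ and $\sigma_j=r+j\delta$ for $0\le j\le n^2$, and let $\Delta_j$ denote the increment over $[\sigma_j,\sigma_{j+1}]$. Define
\[
x_j=(I_{\sigma_j}-I_r)+(B'_t-B'_{\sigma_{j+1}})\qquad(0\le j<n^2).
\]
Then we have the telescoping sum
\begin{equation}\label{tele}
\Phi(I_t-I_r)-\Phi(B'_t-B'_r)=\sum_j\bigl(\Phi(x_j+\Delta_jI)-\Phi(x_j+\Delta_jB')\bigr).
\end{equation}
All implicit constants below are independent of $n$.

{\bf Step 1: expansion.}
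We have $\|\Delta_jB\|=\|\Delta_jB'\|=2\sqrt\delta$. Apply Lemma \ref{taylor}(2) at the point $x_j+\Delta_jB$ with $y=-\Delta_jC$. Then use the Lipschitz property of $\mathcal D$ and Lemma \ref{taylor}(3). This gives
\begin{align*}
\Phi(x_j+\Delta_jI)&=\Phi(x_j)+\tau(\mathcal D(x_j)\Delta_jI)+\mathcal S(x_j;\Delta_jB)\\
&\qquad+O\bigl(\delta^{3/2}+\sqrt\delta\,\|\Delta_jC\|_2+\|\Delta_jC\|_2^2\bigr),\\
\Phi(x_j+\Delta_jB')&=\Phi(x_j)+\tau(\mathcal D(x_j)\Delta_jB')+\mathcal S(x_j;\Delta_jB')+O(\delta^{3/2}).
\end{align*}
By Lemma \ref{drift}, $\sum_j\|\Delta_jC\|_2\le\sqrt\eps$ and $\sum_j\|\Delta_jC\|_2^2\le\delta\eps$. So the error terms add up to $O(1/n)$.

{\bf Step 2: the first order terms vanish.}
The element $\mathcal D(x_j)$ lies in $W^*(M_{\sigma_j},B'_t-B'_{\sigma_{j+1}})$. This algebra is free from the centered element $\Delta_jB'$, so $\tau(\mathcal D(x_j)\Delta_jB')=0$. Since $B'$ is free from $M$, the expectation $E_M$ maps the same algebra into $M_{\sigma_j}$. As $\Delta_jI\in L^2(M)$ and $E_{M_{\sigma_j}}(\Delta_jI)=0$, we also have $\tau(\mathcal D(x_j)\Delta_jI)=0$.

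{\bf Step 3: the second order terms cancel.}
Divide the indices into $n$ blocks of $n$ consecutive indices. If $j$ and $j'$ lie in one block, then
\[
\|x_j-x_{j'}\|_2\le(2+\sqrt\eps)\sqrt{n\delta}=O(n^{-1/2}).
\]
In $\mathcal S(x_j;\Delta_jB)$ and $\mathcal S(x_j;\Delta_jB')$, replace $x_j$ by the first value $x$ in its block. By Lemma \ref{taylor}(1), this changes each term by $O(n^{-1/2}\delta)$, and hence changes the total by $O(n^{-1/2})$.

In a given block $J$, the increments $\Delta_jB$ have the form $\sqrt\delta\,s(h_j)$ for an orthonormal family $(h_j)_{j\in J}$. The same is true of the $\Delta_jB'$. Lemma \ref{average}, applied in $\widetilde M$, shows that both $\sum_{j\in J}\mathcal S(x;\Delta_jB)$ and $\sum_{j\in J}\mathcal S(x;\Delta_jB')$ equal
\[
n\delta\int\tau(g_\theta(x))\,\tau(g'_\theta(x))\,d\nu(\theta)+O(\delta\sqrt n).
\]
The differences, summed over the $n$ blocks, are therefore $O(n^{-1/2})$.

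The three steps show that the right side of \eqref{tele} is $O(n^{-1/2})$. Letting $n\to\infty$ proves \eqref{goal}.
\end{proof}

\section{The proof of the main theorem and its applications}

\begin{proof}[Proof of Theorem \ref{A}]
Take $V$, $B$ and $I$ as in Section 5. Put $t_j=1-2^{-j}$ for $j\ge0$, so that $t_j-t_{j-1}=2^{-j}$. For $j\ge1$, define
\[
w_j=2^{j/2}\,1_{[t_{j-1},t_j]}\in V,\qquad z_j=2^{j/2}(I_{t_j}-I_{t_{j-1}}).
\]
The $w_j$ are orthonormal. By Lemma \ref{drift} and Theorem \ref{levy}, $z_j$ is a standard semicircular element of $M_{t_j}$ which is free from $M_{t_{j-1}}$. The latter algebra contains $Q$ and $z_1,\ldots,z_{j-1}$. By induction and the associativity of freeness, $Q,z_1,z_2,\ldots$ are freely independent. Finally, by the Cauchy--Schwarz inequality,
\[
\sum_j\|z_j-s(w_j)\|_2^2=\sum_j2^j\Bigl\|\int_{t_{j-1}}^{t_j}b(t)\,dt\Bigr\|_2^2\le\int_0^1\|b(t)\|_2^2\,dt\le\eps .\qedhere
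\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
For $n=\infty$, apply Theorem \ref{A} with $P=\C$, and put $N=W^*(z_j:j\ge1)\cong L(\F_\infty)$. This algebra contains Haar unitaries. Moreover $Q\vee N=Q*N$, and the free product of a hyperfinite algebra with $L(\F_\infty)$ is isomorphic to $L(\F_\infty)$ \cite{Dy93}. For finite $n$, use the theorem of \cite{OAI26} that $L(\F_n)\cong L(\F_\infty)$ for all $n\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
It suffices to show that $M\cong P*L(\F_\infty)$ for a Connes embeddable $P$.

(1) We use two formulas of Dykema and R\u adulescu \cite{DR00} for amplifications of free products of $\mathrm{II}_1$ factors:
\[
(M_1*M_2)^{1/2}\cong M_1^{1/2}*M_2^{1/2}*L(\F_3),\qquad\Bigl(\mathop{*}_{i\in\mathbb N}N_i\Bigr)^t\cong\mathop{*}_{i\in\mathbb N}N_i^t .
\]
Let $M=M_1*M_2$ and $P_0=M_1^{1/2}*M_2^{1/2}$. By the first formula and \cite{OAI26}, $M^{1/2}\cong P_0*L(\F_\infty)$. Write $L(\F_\infty)$ as a free product of infinitely many copies of itself, and recall that it is isomorphic to its amplifications. The second formula, with $t=2$, gives $M\cong P_0^2*L(\F_\infty)$. The factor $P_0^2$ is Connes embeddable, because this property passes to amplifications and, by \cite{Po95}, to free products.

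(2) Guionnet and Shlyakhtenko \cite{GS14} proved that there is $q_0(n)>0$ such that $\Gamma_q(\R^n)\cong L(\F_n)$ for $|q|<q_0(n)$. By \cite{OAI26}, we may take $P=\C$.
\end{proof}

\begin{rem}
Theorem \ref{A} contains the absence of Cartan subalgebras in $M$. Let $Q$ be diffuse, let $z$ be a standard semicircular element free from $Q$, and let $u\in\mathcal U(M)$ normalize $Q$. Choose unitaries $a_n\in Q$ tending weakly to zero, and put $b_n=u^*a_nu\in Q$. Then $\langle z,u\rangle=\langle a_nzb_n^*,u\rangle$. By freeness, $QzQ$ spans a copy of the coarse $Q$-bimodule, so $a_nzb_n^*\to0$ weakly. Thus $z$ is orthogonal to the whole normalizer of $Q$.
\end{rem}

\end{document}
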